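# Positive operators without invariant subspaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a positive operator without non-trivial closed invariant subspaces on every separable Banach lattice through which the identity of $c_0$ or of $\ell^1$ factors positively. This covers $\ell^1$, $c_0$, $L^1[0,1]$ and all separable non-reflexive Banach lattices with order continuous norm, and it disproves a conjecture of Abramovich, Aliprantis and Burkinshaw. The operator is a norm limit of operators which, up to similarity and a finite-dimensional summand, are induced by a dynamical Banach bundle.

## 1. Introduction

*Positivity* is one of the oldest sources of invariant subspaces, see Chapter 10 of [AA02]. By a theorem of Krein, the adjoint of a positive operator on $C(K)$ has an eigenvector (see [KR48]). A positive compact quasinilpotent operator leaves a non-trivial closed ideal invariant (see [dP86]), and so does a positive operator on $\ell^p$ which is quasinilpotent at a nonzero positive vector (see [AAB93]). Results of this kind led Abramovich, Aliprantis and Burkinshaw to conjecture that *every positive operator on a separable Banach lattice of dimension at least two has a non-trivial closed invariant subspace* (see [AAB98] and [AA02]).

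Without positivity, counterexamples go back to Enflo [Enf87] and Read, who found them on $\ell^1$ and $c_0$ (see [Rea85], [Rea86], [Rea89], and [GR14] for a general approach). Troitsky showed that the modulus of Read's quasinilpotent operator has an eigenvector [Tro98]. The result closest to ours is due to Sirotkin, whose counterexample on $\ell^1$ has only one negative matrix entry [Sir06]. Kitover and Wickstead constructed positive operators without invariant closed *sublattices* [KW07].

More recently, counterexamples on Hilbert space have been announced (see [Cla26] and [Bad26]). We do not use them and know of no positive version. Bishop's operators, the classical positive candidates, have now all been shown to have hyperinvariant subspaces (see [GM26] and [Tca26]).

In this article we show that the conjecture is false. It fails on every separable Banach lattice containing a positively complemented copy of $c_0$ or $\ell^1$. Our method does not apply to reflexive lattices.

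Part of our construction can be phrased in terms of the correspondence of Kreidler and Siewert [KS19] between dynamical Banach bundles and dynamical AM- and AL-modules. Regarding $c_0$ and $\ell^1$ as the two modules of sections of a bundle over a countable set, we can prescribe a positive operator fiber by fiber and estimate its polynomials fiberwise. We then couple the fibers so as to destroy all invariant subspaces. The repeated copies of finite chains used for this, the projections $Q_m$ and Lemma 4.4 are modeled on Read's work (see [Rea86], [Rea89] and [Rea97]).

Two further ingredients give positivity. Each finite stage carries one nonzero eigenvalue, and raising it slightly makes room for perturbations of either sign. Fibers of Volterra type push the corresponding eigenvectors to infinity, while still admitting polynomials of small norm with arbitrarily many prescribed derivatives at zero.

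Section 2 introduces the bundles and the Volterra fibers (see Lemma 2.3). In Section 3 we exhaust the lattice by suitable finite rank projections and prove the perturbation result (see Proposition 3.5). Section 4 contains the main result, Theorem 4.1. In Section 5 we apply it to concrete spaces and obtain a converse to Krein's theorem (see Corollaries 5.1 and 5.2).

All Banach lattices are complex. The real case follows, since the complexification of an invariant subspace is invariant. An operator is *real* if it maps real vectors to real vectors, and a subspace is *real* if it is spanned by real vectors. An operator is *transitive* if it has no closed invariant subspaces besides $\{0\}$ and the whole space. We write $x\otimes x'$ for the map $y\mapsto x'(y)x$ and refer to [MN91] for Banach lattices.

## 2. Nilpotent dynamical Banach bundles

Throughout, $Z$ is one of the spaces $c_0$ and $\ell^1$. We equip $\mathbb C^d$ with the maximum norm in the first case and with the sum norm in the second. Unit vectors are denoted by $\delta_1,\delta_2,\dots$

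### 2.1. Modules of sections

**Definition 2.1.** A *nilpotent bundle* $(E;D)$ over a countable set $\Omega$ consists of fibers $E_\omega=\mathbb C^{d(\omega)}$ and positive nilpotent contractions $D_\omega$ on $E_\omega$ for $\omega\in\Omega$.

In the language of [KS19], this is an $\mathbb N_0$-dynamical Banach bundle over the trivial action on $\Omega$. Let $\Gamma(E)$ be the AM-module of sections vanishing at infinity if $Z=c_0$, and the AL-module of summable sections if $Z=\ell^1$. The bundle induces the positive operator $\mathcal T_D$ on $\Gamma(E)$ with $(\mathcal T_Ds)(\omega)=D_\omega s(\omega)$.

In both cases a bundle morphism and the induced module homomorphism have the same norm (see Subsections 5.1 and 5.2 of [KS19]; over a discrete base this is elementary). Hence
$$\|p(\mathcal T_D)\|=\sup_{\omega\in\Omega}\|p(D_\omega)\|\quad\text{for every polynomial }p.\tag{2.1}$$

### 2.2. Volterra fibers

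**Example 2.2.** Let $\Lambda_d$ be the shift on $\mathbb C^d$, so $\Lambda_d\delta_j=\delta_{j+1}$ for $j<d$ and $\Lambda_d\delta_d=0$. The following are positive nilpotent contractions.

1. The matrices $w\Lambda_d$ for $0\le w\le1$.
2. The *Volterra matrices* $H_{\gamma,L}:=h_\gamma(\Lambda_L)$ for $0<\gamma<1$ and $L\ge2$, where
$$h_\gamma(\zeta):=\frac{\gamma\zeta}{1-(1-\gamma)\zeta}=\sum_{j\ge1}\gamma(1-\gamma)^{j-1}\zeta^j .$$

The matrices in 2. discretize convolution with $e^{-t}$ on the half-line. Accordingly, for a polynomial $p(z)=\sum_{k\ge1}p_kz^k$ we set
$$\tilde p(t):=\sum_{k\ge1}p_k\frac{t^{k-1}}{(k-1)!}e^{-t},\qquad \|p\|_*:=\int_0^\infty|\tilde p(t)|\,dt .$$

**Lemma 2.3.** *Let $0<\rho<1$ and let $q$ be a polynomial with $q(0)=0$.*

(i) *We have $|q(\rho)|\le\|q\|_*$ and $\limsup_{\gamma\to0}\sup_L\|q(H_{\gamma,L})\|\le\|q\|_*$.*

(ii) *For $N\ge1$ and $\varepsilon>0$ there is a polynomial $p$ with $p\equiv q \pmod{z^N}$ and $\|p\|_*<\varepsilon$.*

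(iii) *For fixed $\gamma$, the last coordinate of $(\rho-H_{\gamma,L})^{-1}\delta_1$ tends to $+\infty$ as $L\to\infty$.*

*Proof.* (i) With $s:=1/\rho-1>0$ we have $q(\rho)=\int_0^\infty\tilde q(t)e^{-st}\,dt$, which gives the first inequality.

The Taylor coefficients of $h_\gamma^k$ are $a_{k,j}=\binom{j-1}{k-1}\gamma^k(1-\gamma)^{j-k}$. As $\gamma\to0$, the probability densities $t\mapsto\gamma^{-1}a_{k,\lceil t/\gamma\rceil}$ converge pointwise to $t^{k-1}e^{-t}/(k-1)!$. By Scheffé's lemma they converge in $L^1(0,\infty)$. Thus the sum of the moduli of the Taylor coefficients of $q\circ h_\gamma$ tends to $\|q\|_*$. This sum bounds $\|q(H_{\gamma,L})\|$ for every $L$.

(ii) It suffices to show that the functions $t^ke^{-t}$ with $k\ge N-1$ span a dense subspace of $L^1(0,\infty)$. Suppose that $g\in L^\infty(0,\infty)$ annihilates them. The Laplace transform of $t^{N-1}g(t)$ is holomorphic on the right half-plane and vanishes to infinite order at $1$. Hence $g=0$.

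(iii) With $r:=1-\gamma+\gamma/\rho>1$ we have
$$\frac1{\rho-h_\gamma(\zeta)}=\frac1\rho+\frac{\gamma}{\rho^2}\cdot\frac{\zeta}{1-r\zeta}.$$
The coordinate in question is therefore $\gamma\rho^{-2}r^{L-2}$. ∎

## 3. Positive operators of finite rank

In this section $X$ is a separable Banach lattice with positive operators $J\colon Z\to X$ and $R\colon X\to Z$ such that $RJ=I$. We write $e_j:=J\delta_j$, and $e_j'(x)$ for the $j$-th coordinate of $Rx$.

### 3.1. Admissible projections

**Definition 3.1.** A real finite rank projection $P$ on $X$ is *admissible* if there are positive elements $u\in\operatorname{ran}P$ and $u'\in\operatorname{ran}P'$ such that $\operatorname{ran}P$ lies in the ideal generated by $u$, and $\operatorname{ran}P'$ lies in the ideal generated by $u'$.

**Proposition 3.2.** *After replacing $J$ and $R$ by another such pair, there are admissible projections $\Pi_i$ and integers $1=M_1<M_2<\dots$ with the following properties.*

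(i) *$\Pi_1=e_1\otimes e_1'$, and $\Pi_i\Pi_k=\Pi_{\min(i,k)}$ for all $i,k$.*

(ii) *The union of the ranges is dense in $X$, and the kernels intersect in $\{0\}$.*

(iii) *For $j\le M_i$ we have $\Pi_ie_j=e_j$ and $e_j'\Pi_i=e_j'$. For $j>M_i$ we have $\Pi_ie_j=0$ and $e_j'\Pi_i=0$.*

For $X=Z$ the coordinate projections will do, so a reader interested only in $c_0$ and $\ell^1$ may pass to Subsection 3.2. The general case requires a lemma. In the rest of this subsection all vectors and functionals are real.

**Lemma 3.3.** *One can choose $J$ and $R$ such that the ideal*
$$X_0:=\{x: e_j'(|x|)=0\text{ for all large }j\}$$
*is dense and the ideal*
$$X_0':=\{x':|x'|(e_j)=0\text{ for all large }j\}$$
*separates points.*

*Proof.* For positive $x'$ and $v$ let $x'_v$ be the functional with $x'_v(x)=\sup_nx'(x\wedge nv)$ for $x\ge0$. It satisfies $0\le x'_v\le x'$ and $x'_v(v)=x'(v)$, and it vanishes on vectors disjoint from $v$.

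Denote the original vectors and functionals by $f_j$ and $f_j'$. Since $X$ is separable, it has a quasi-interior point $u$. Passing to a subsequence, we may assume $f_j'(u)\le4^{-j}$. Then $g_j:=(f_j-2^ju)^+$ satisfies $f_j'(g_j)\ge1/2$. Put
$$e_j:=g_j/f_j'(g_j),\qquad e_j':=(f_j')_{g_j}.$$
We have $e_j'(e_j)=1$, $0\le e_j\le2f_j$ and $0\le e_j'\le f_j'$. So this system is biorthogonal and defines bounded positive operators $J$ and $R$ with $RJ=I$.

The vectors $u_N:=(u-\sum_{j>N}2^{-j}f_j)^+$ converge to $u$. For $j>N$ we have $u_N\le2^{-j}(f_j-2^ju)^-$, so $u_N$ is disjoint from $g_j$. Thus $u_N\in X_0$, and $x'_{u_N}\in X_0'$ for every $x'\ge0$.

The closed ideal $\overline{X_0}$ therefore contains $u$, so $X_0$ is dense. If the ideal $X_0'$ annihilates $x$, then it annihilates $|x|$. This gives $|x|\wedge u_N=0$ for all $N$, hence $|x|\wedge u=0$ and $x=0$. ∎

*Proof (of Proposition 3.2).* Start with the system and the ideals of Lemma 3.3. Set the pairs $(e_j,e_j')$ of odd index aside as *spare pairs*. Renumber the others, and let $J$ and $R$ refer to them from now on. Define
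$$N:=X_0\cap\ker R,\qquad N':=\{x'\in X_0':x'J=0\}.$$
Then $X_0=\operatorname{lin}\{e_j\}\oplus N$ and $X_0'=\operatorname{lin}\{e_j'\}\oplus N'$, and $N$ and $N'$ separate each other. By separability we find $x_i\in N$ and $x_i'\in N'$ such that the $e_j$ and $x_i$ span a dense subspace, and the $e_j'$ and $x_i'$ separate points.

Call finite-dimensional subspaces $A\subset N$ and $A'\subset N'$ a *dual pair* if their pairing is non-degenerate. Any two finite-dimensional subspaces of $N$ and $N'$ are contained in a dual pair. We construct increasing dual pairs $(A_i,A_i')$, starting with $A_1=\{0\}$ and $A_1'=\{0\}$. The projection $\Pi_i$ is the one with
$$\operatorname{ran}\Pi_i=\operatorname{lin}\{e_j:j\le M_i\}\oplus A_i,\qquad \operatorname{ran}\Pi_i'=\operatorname{lin}\{e_j':j\le M_i\}\oplus A_i'.$$

Given $(A_i,A_i')$, enlarge it to a dual pair $(A,A')$ with $x_i\in A$ and $x_i'\in A'$. Choose positive $u\in X_0$ and $u'\in X_0'$ whose ideals contain $A$ and $A'$. Choose a spare pair $(s,s')$ with $s'(u)=u'(s)=0$. For $t>0$ put
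$$A_{i+1}:=A+\mathbb R(u-JRu+ts),\qquad A_{i+1}':=A'+\mathbb R(u'-u'JR+s').$$
In the pairing matrix only the corner entry depends on $t$, and it does so with slope one. Since $(A,A')$ is a dual pair, the determinant is nonzero for a suitable $t>0$.

Finally take $M_{i+1}>M_i$ so large that the finite sums $JRu$ and $u'JR$ involve only indices $j\le M_{i+1}$. Then $u+ts+\sum_{j\le M_{i+1}}e_j$ and $u'+s'+\sum_{j\le M_{i+1}}e_j'$ show that $\Pi_{i+1}$ is admissible. Properties (i)–(iii) hold by construction. ∎

### 3.2. Perron operators

**Definition 3.4.** Let $P$ be an admissible projection with range $F$ of dimension $d$. A *Perron operator on $P$* is a positive operator $B=PBP$ on $X$ such that $B|_F$ has characteristic polynomial $z^{d-1}(z-\rho)$ for some $\rho>0$.

In this situation $\rho^{-d}B^d$ is a positive projection of rank one. We write it as $\psi\otimes\varphi$ with $\psi\ge0$, $\varphi\ge0$ and $\varphi(\psi)=1$. Then $F=V\oplus\mathbb C\psi$, and $B$ is nilpotent on $V:=F\cap\ker\varphi$.

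If $\Delta$ is a positive nilpotent matrix on $\mathbb C^k$ and $\Theta\colon\mathbb C^k\to F$ is real, then
$$B\Theta-\Theta\Delta\ge0\quad\text{implies}\quad\varphi\Theta=\varphi(B\Theta-\Theta\Delta)(\rho-\Delta)^{-1}\ge0.\tag{3.1}$$

The next result shows that positivity does not restrict the way in which the Jordan chains of $B|_V$ can be linked. Its proof uses Brauer's device of moving a single eigenvalue by a rank one perturbation [Bra52].

**Proposition 3.5.** *Let $B$ be a Perron operator on $P$, and let $\mathcal W$ be a chain of real $B$-invariant subspaces of $V$. Let finitely many pairs $(\Theta_l,\Delta_l)$ as above satisfy $B\Theta_l-\Theta_l\Delta_l\ge0$. For every $\varepsilon>0$ there are a Perron operator $\tilde B$ on $P$ with eigenvalue $\tilde\rho$, an invertible real operator $S$ on $F$, and real maps $\tilde\Theta_l$ into $F$ such that the following hold.*

(i) *The numbers $\|\tilde B-B\|$, $|\tilde\rho-\rho|$, $\|S-I\|$ and $\|\tilde\Theta_l-\Theta_l\|$ are less than $\varepsilon$.*

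(ii) *$\tilde B\tilde\Theta_l-\tilde\Theta_l\Delta_l\ge0$ for all $l$.*

(iii) *$\tilde BS\psi=\tilde\rho S\psi$. The operator $S^{-1}\tilde BS$ leaves $V$ and all members of $\mathcal W$ invariant, and on $V$ it is nilpotent with a single Jordan block.*

*Proof.* Take $u$ and $u'$ from Definition 3.1. Call a real operator $A=PAP$ *strictly positive* if $A\ge c\,u\otimes u'$ for some $c>0$. Call a real map $C\colon\mathbb C^k\to F$ *strictly positive* if $C\delta_j\ge cu$ for all $j$ and some $c>0$. By admissibility, both conditions are open in the respective finite-dimensional real spaces. We now choose four small positive parameters $t,r,s,\sigma$, in this order.

Let $B_1:=B+t\,u\otimes\varphi$. Since $\varphi(u)>0$, we have $\rho_1:=\rho+t\varphi(u)>\rho$. The vector
$$\psi_1:=t(\rho_1-B)^{-1}u\ \ge\ (t/\rho_1)u$$
satisfies $\varphi(\psi_1)=1$ and $B_1\psi_1=\rho_1\psi_1$. Decomposing $u$ along $V\oplus\mathbb C\psi$ shows that $\psi_1\to\psi$ as $t\to0$. Note that $B_1=B$ on $V$.

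Let $\mathbf 1$ be the functional summing the coordinates, and put $\tilde\Theta_l:=\Theta_l+r\,\psi_1\otimes\mathbf 1(\rho_1-\Delta_l)^{-1}$. By (3.1) the map
$$B_1\tilde\Theta_l-\tilde\Theta_l\Delta_l=(B\Theta_l-\Theta_l\Delta_l)+t\,u\otimes\varphi\Theta_l+r\,\psi_1\otimes\mathbf 1$$
is strictly positive.

The operator $B_2:=B_1+s\,\psi_1\otimes u'$ is strictly positive. For small $s$, so are the maps $B_2\tilde\Theta_l-\tilde\Theta_l\Delta_l$. With $\tilde\rho:=\rho_1+su'(\psi_1)$ define
$$S\psi:=\psi_1,\qquad Sv:=v-s\,u'\big((\tilde\rho-B)^{-1}v\big)\psi_1\quad(v\in V).$$
A direct computation gives $B_2S\psi=\tilde\rho S\psi$, and $B_2Sv=SBv$ for $v\in V$. Moreover, $S\to I$ as $t,s\to0$.

Choose a real basis $v_1,\dots,v_{d-1}$ of $V$ such that $Bv_i\in\operatorname{lin}\{v_j:j<i\}$ and every member of $\mathcal W$ is spanned by an initial segment. Define $\Lambda$ on $F$ by $\Lambda\psi=\Lambda v_1=0$ and $\Lambda v_i=v_{i-1}$ for $i>1$. For all but finitely many $\sigma$, the strictly triangular matrix $(B+\sigma\Lambda)|_V$ has no zero on its superdiagonal, so it is a single Jordan block. For small such $\sigma$, the operator $\tilde B:=B_2+\sigma S\Lambda S^{-1}P$ has all the required properties. ∎

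## 4. Transitive positive operators

The main result of this article is the following.

**Theorem 4.1.** *Let $X$ be a separable Banach lattice and let $Z$ be $c_0$ or $\ell^1$. If there are positive operators $J\colon Z\to X$ and $R\colon X\to Z$ with $RJ=I$, then there is a transitive positive operator on $X$.*

We prove it by constructing a bundle together with a sequence of Perron operators, and then passing to a limit.

### 4.1. The construction

Fix $J$, $R$, $\Pi_i$ and $M_i$ as in Proposition 3.2. We use the equivalent norm $\|Rx\|_Z+\|x-JRx\|$ on $X$, for which $J$ is an isometry and $R$ is a contraction. It need not be a lattice norm.

Choose real vectors $y_1=0$ and $y_n\in\operatorname{ran}\Pi_{n-1}$ such that every real vector of $X$ is the limit of a subsequence of $(y_n)$. Set
$$\kappa:=1\ \text{ if }Z=\ell^1,\qquad\kappa:=0\ \text{ if }Z=c_0 .$$

We will select a subsequence $(P_n)$ of $(\Pi_i)$ with $P_1=\Pi_1$, and we write $F_n:=\operatorname{ran}P_n$ and $d_n:=\dim F_n$. The bundle $(E;D)$ will live over $\Omega=\bigcup_{n\ge2}\Omega_n$, where
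$$\Omega_n:=\{(n,+),(n,-),(n,0),(n,1),\dots,(n,n-1)\}.$$
If $P_{n-1}=\Pi_i$ and $P_n=\Pi_k$, the indices $M_i<j\le M_k$ are split into blocks of sizes $\dim E_\omega$ for $\omega\in\Omega_n$. This identifies $Z$ with $\mathbb C\oplus\Gamma(E)$.

Let $\iota_\omega\colon E_\omega\to X$ and $\pi_\omega\colon X\to E_\omega$ be the corresponding parts of $J$ and $R$. They are positive contractions. For $\omega\in\Omega_n$ we have $P_m\iota_\omega=\iota_\omega$ and $\pi_\omega P_m=\pi_\omega$ if $m\ge n$, and both products vanish if $m<n$.

At stage $n$ we also choose

- a Perron operator $T_n$ on $P_n$, with data $\rho_n,\psi_n,\varphi_n$,
- a matrix $\Delta_n=w_n\Lambda_{d_n}$ with $0<w_n\le1$,
- real maps $\Theta_{n,l}\colon\mathbb C^{d_l}\to F_n$ for $1\le l\le n$,
- a finite set $\mathcal P_n$ of polynomials.

The fiber over $(n,l)$, for $1\le l<n$, is always $\mathbb C^{d_l}$ with $D_{n,l}=\Delta_l$. We start with $T_1=\frac12P_1$, $w_1=1$, $\Theta_{1,1}=0$ and $\mathcal P_1=\emptyset$.

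Let $K_n$ be a constant with $\|p(A)-p(A')\|\le K_n\|A-A'\|$ for all $p\in\mathcal P_n$ and all operators $A,A'$ of norm at most $2$. Put
$$c_n:=\|\Theta_{n,n}\|+2,\qquad \varepsilon_n:=2^{-n}\Big(1+\sum_{l<n}(c_l+K_l)\Big)^{-1},\qquad r_n:=\|P_n\|+\sum_{l<n}c_l .$$
Note that $\varepsilon_n$ is known before stage $n$ begins. Finally we abbreviate
$$C_{n,l}:=T_n\Theta_{n,l}-\Theta_{n,l}\Delta_l\quad(l\le n),\qquad \Xi_{n,l}:=\Theta_{n-1,l}-\iota_{n,l}\quad(l<n),$$
$$A_n:=T_{n-1}+\sum_{\omega\in\Omega_n}\iota_\omega D_\omega\pi_\omega+\sum_{l<n}C_{n-1,l}\,\pi_{n,l},$$
$$Y_{n,k}:=\mathbb C\psi_{n-1}+\operatorname{ran}\iota_{n,+}+\operatorname{ran}\iota_{n,0}+\sum_{l\le k}\operatorname{ran}\Xi_{n,l}\quad(1\le k<n).$$
Sums over $l$ always start at $l=1$.

**Proposition 4.2.** *The choices can be made so that the following hold for every $n\ge2$.*

(a) *$\rho_n<1$ and $\|P_{n-1}\psi_n\|\le\|\pi_{n,+}\psi_n\|$.*

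(b) *$C_{n,l}\ge0$ for $l<n$, $C_{n,n}=0$, and $\|\Theta_{n,n}\delta_1-ny_n\|\le1$.*

(c) *$\sum_{l<n}\|\Theta_{n,l}-\Theta_{n-1,l}+(1-\kappa)\iota_{n,l}\|<\varepsilon_n$.*

(d) *$\|T_n-A_n\|+\sum_{l<n}\|C_{n,l}-\kappa C_{n-1,l}\|<\varepsilon_n$.*

(e) *Each $p\in\mathcal P_n$ is divisible by $z^{d_{n-1}}$ and satisfies $\|p\|_*<\varepsilon_n$. If $1\le k<n$ and $g\in F_n$ satisfies $\|g\|\le r_n$ and $\operatorname{dist}(g,Y_{n,k})\ge\varepsilon_n$, then $\|p(T_n)g-ky_k\|<6$ for some $p\in\mathcal P_n$.*

(f) *For $m<n$, $p\in\mathcal P_m$ and $\omega\in\Omega_n$ we have $\|p(D_\omega)\|\le\varepsilon_m$. For $m\le n$ and $p\in\mathcal P_m$ we have $\|p(\Delta_n)\|\le\varepsilon_m$.*

If $Z=c_0$, then any finite sum of the maps $\iota_{i,l}$ over distinct $i$ has norm at most one. So in both cases (b) and (c), as far as they have been established, imply
$$\|\Theta_{n,l}\|\le c_l,\qquad\|\Theta_{n,l}\delta_1-ly_l\|\le3\qquad(l\le n).\tag{4.1}$$

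*Proof.* Assume that the stages before $n$ are complete. Write $\rho,\psi,\varphi$ for the data of $T_{n-1}$.

*Step 1: The new fibers.* By (e) and Lemma 2.3 (i) there is $\gamma$ with $\|p(H_{\gamma,L})\|\le\varepsilon_m$ for all $m<n$, $p\in\mathcal P_m$ and $L\ge2$. Next choose $\eta>0$ with
$$\eta\Big(\|\varphi\|+\|\psi\|+\|\varphi\|\sum_{l<n}c_l\Big)<\varepsilon_n.\tag{4.2}$$
By Lemma 2.3 (iii) there is $L$ such that, with $H:=H_{\gamma,L}$, the last coordinate $\beta$ of $\eta(\rho-H)^{-1}\delta_1$ satisfies
$$\beta>\max\big(\|\psi\|,\ n|\varphi(y_n)|\big).\tag{4.3}$$

Put $E_{n,\pm}:=\mathbb C^L$ and $D_{n,\pm}:=H$. Choose $P_n$ so far out in the sequence $(\Pi_i)$ that at least $(n-1)d_{n-1}$ indices are left over after the other fibers have been placed. These indices form the fiber $E_{n,0}$, and we set $D_{n,0}:=0$.

The first part of (f) now holds. Indeed, for $\omega=(n,l)$ with $1\le l<m$ we have $p(\Delta_l)=0$, because $z^{d_l}$ divides $p$. For $l\ge m$ we use the second part of (f) at stage $l$.

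*Step 2: A positive coupling.* Let $a:=\iota_{n,+}\delta_1$, and let $b(x)$ be the last coordinate of $\pi_{n,-}x$. The operator
$$B:=A_n+\eta\,(a\otimes\varphi+\psi\otimes b)$$
is positive and satisfies $B=P_nBP_n$. It is block triangular with respect to
$$\operatorname{ran}\iota_{n,+}\ \subset\ \operatorname{ran}\iota_{n,+}\oplus F_{n-1}\ \subset\ F_n .$$
The middle diagonal block is $T_{n-1}$ and the other two are nilpotent. So $B$ is a Perron operator on $P_n$ with eigenvalue $\rho$. Its eigenvector is
$$\psi_B=\psi+\eta\,\iota_{n,+}(\rho-H)^{-1}\delta_1 .$$
By (4.3) we have $\|P_{n-1}\psi_B\|<\|\pi_{n,+}\psi_B\|$.

The corresponding functional $\varphi_B$ vanishes on $\operatorname{ran}\iota_{n,+}$ and therefore agrees with $\varphi$ on $F_{n-1}$. On the fiber $E_{n,-}$, the equation $\varphi_BB=\rho\varphi_B$ reads $\varphi_B\iota_{n,-}(\rho-H)=\eta\,b\,\iota_{n,-}$. Hence $\varphi_B(\iota_{n,-}\delta_1)=\beta$. The real vector
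$$v_*:=ny_n-n\varphi(y_n)\beta^{-1}\iota_{n,-}\delta_1$$
thus lies in $V:=F_n\cap\ker\varphi_B$, and $\|v_*-ny_n\|<1$ by (4.3).

For $l<n$ put $\Theta_l:=\Theta_{n-1,l}-(1-\kappa)\iota_{n,l}$. Since $B\iota_{n,l}=\iota_{n,l}\Delta_l+C_{n-1,l}$, we obtain
$$B\Theta_l-\Theta_l\Delta_l=\kappa C_{n-1,l}+\eta\,a\otimes\varphi\Theta_{n-1,l},\tag{4.4}$$
$$B\,\Xi_{n,l}-\Xi_{n,l}\Delta_l=\eta\,a\otimes\varphi\Theta_{n-1,l}.\tag{4.5}$$
The map in (4.4) is positive by (3.1), applied to $T_{n-1}$. By (4.1), (4.2) and (4.4), the strict inequalities (c) and (d) hold with $B$ and $\Theta_l$ in place of $T_n$ and $\Theta_{n,l}$.

*Step 3: Linking the chains.* Choose increasing real subspaces $U_j\subset\operatorname{ran}\iota_{n,0}$ of dimension $jd_{n-1}$ for $0\le j<n$. For $1\le k<n$ set
$$W_k:=\operatorname{ran}\iota_{n,+}+U_{k-1}+\sum_{l\le k}\operatorname{ran}\Xi_{n,l},\qquad W_k':=W_k+U_k .$$
By (4.5) these spaces are $B$-invariant and $B$ is nilpotent on them. They form a chain $W_1\subset W_1'\subset W_2\subset\dots\subset W_{n-1}'$ in $V$, and
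$$\dim W_k'-\dim W_k=d_{n-1},\qquad W_k'+\mathbb C\psi_B\subset Y_{n,k}.\tag{4.6}$$
The vector $x_k:=\Xi_{n,k}\delta_1\in W_k$ satisfies $\|x_k-ky_k\|\le4$ by (4.1).

Apply Proposition 3.5 to $B$, this chain and the pairs $(\Theta_l,\Delta_l)$. Put $T_n:=\tilde B$ and $\Theta_{n,l}:=\tilde\Theta_l$ for $l<n$. Then $C_{n,l}\ge0$, and $\psi_n$ is a multiple of $S\psi_B$. If the parameter $\varepsilon$ of that proposition is small enough, then (a), (c) and (d) hold, and
$$\|Sv_*-ny_n\|<1,\qquad\|Sx_k-ky_k\|<5\quad(k<n),\qquad r_n\|S^{-1}-I\|<\varepsilon_n.\tag{4.7}$$

*Step 4: The polynomials.* Let $k$ and $g$ be as in (e). By (4.6) and (4.7) we can write $S^{-1}g=v+c\psi_B$ with $c\in\mathbb C$ and $v\in V\setminus W_k'$.

The operator $N:=S^{-1}T_nS|_V$ is a single nilpotent Jordan block. It therefore has exactly one invariant subspace $V_i$ of each dimension $i$, and $NV_i=V_{i-1}$. The vector $v$ generates some $V_i$ with $i>\dim W_k'$. By (4.6) we get $N^{d_{n-1}}V_i\supset W_k$. So there is a polynomial $q$, divisible by $z^{d_{n-1}}$, with $q(N)v=x_k$.

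By Lemma 2.3 (ii) there are polynomials $p\equiv q\pmod{z^{d_n}}$ with $\|p\|_*$ arbitrarily small. They are divisible by $z^{d_{n-1}}$ and satisfy
$$p(T_n)g=Sx_k+c\,p(\rho_n)S\psi_B .$$
Since $|p(\rho_n)|\le\|p\|_*$, one of them has $\|p\|_*<\varepsilon_n$ and $\|p(T_n)g-ky_k\|<6$. The last inequality persists in a neighborhood of $g$. For each $k$ the vectors $g$ in question form a compact set, so finitely many polynomials suffice. This defines $\mathcal P_n$ and gives (e).

*Step 5: The new chain.* All polynomials chosen so far vanish at $0$. Hence the second part of (f) holds for a sufficiently small $w_n\in(0,1]$. Define
$$\Theta_{n,n}\delta_j:=w_n^{1-j}\,T_n^{j-1}Sv_*\qquad(1\le j\le d_n).$$
Since $T_n^{d_n}Sv_*=0$, we have $C_{n,n}=0$. Together with (4.7) this completes (b). ∎

### 4.2. The limit operator

For $l\le m$ define positive contractions $\sigma_{m,l}\colon X\to\mathbb C^{d_l}$ by
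$$\sigma_{m,l}:=\sum_{n>m}\pi_{n,l}\ \text{ if }Z=\ell^1,\qquad\sigma_{m,l}:=\pi_{m+1,l}\ \text{ if }Z=c_0 ,$$
where the series converges strongly. In both cases $\sigma_{m,l}P_m=0$, and
$$\sigma_{m-1,l}=\pi_{m,l}+\kappa\,\sigma_{m,l}\quad(l<m),\qquad\lim_{m\to\infty}\sigma_{m,l}f=0\quad(f\in X).\tag{4.8}$$

Let $\mathcal D_m:=\sum_{n>m}\sum_{\omega\in\Omega_n}\iota_\omega D_\omega\pi_\omega$. This is the operator induced by the part of the bundle over $\bigcup_{n>m}\Omega_n$, transported to $X$ by $J$ and $R$. It is a positive contraction with $\mathcal D_mP_m=P_m\mathcal D_m=0$ and $\sigma_{m,l}\mathcal D_m=\Delta_l\sigma_{m,l}$. Put
$$\widehat T_m:=T_m+\mathcal D_m+\sum_{l<m}C_{m,l}\sigma_{m,l},\qquad G_m:=\sum_{l<m}\Theta_{m,l}\sigma_{m,l},\qquad Q_m:=P_m+G_m .$$
Each $\widehat T_m$ is positive. The operator $Q_m$ maps $X$ into $F_m$, and $\|Q_m\|\le r_m$ by (4.1).

**Lemma 4.3.** *The operators $\widehat T_m$ converge in norm to a positive operator $T$. For $m\ge2$ and $p\in\mathcal P_m$,*
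$$\|p(T)-p(T_m)Q_m\|\le2^{1-m}.$$

*Proof.* Using $C_{n-1,n-1}=0$ and (4.8) we find
$$\widehat T_n-\widehat T_{n-1}=(T_n-A_n)+\sum_{l<n}(C_{n,l}-\kappa C_{n-1,l})\,\sigma_{n,l}.$$
By (d) this has norm less than $\varepsilon_n$. So the positive limit $T$ exists. Since $\|\widehat T_1\|\le3/2$, all these operators have norm at most $2$, and
$$\|p(T)-p(\widehat T_m)\|\le K_m\sum_{n>m}\varepsilon_n\le2^{-m}.$$

We have $G_m^2=G_mT_m=\mathcal D_mG_m=0$ and $T_mG_m-G_m\mathcal D_m=\sum_{l<m}C_{m,l}\sigma_{m,l}$. Therefore
$$\widehat T_m=(I+G_m)^{-1}(T_m+\mathcal D_m)(I+G_m).$$
As $p(0)=0$ and $T_m\mathcal D_m=\mathcal D_mT_m=0$, this yields
$$p(\widehat T_m)=p(T_m)Q_m+(I-G_m)\,p(\mathcal D_m).$$
By (2.1) and (f) we have $\|p(\mathcal D_m)\|\le\varepsilon_m$. So the last term has norm at most $(1+\sum_{l<m}c_l)\varepsilon_m\le2^{-m}$. ∎

It remains to show that no nonzero vector eventually escapes the condition in (e).

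**Lemma 4.4.** *Let $f\in X$ with $\|f\|=1$ and let $k\ge1$. Then $\operatorname{dist}(Q_mf,Y_{m,k})\ge\varepsilon_m$ for infinitely many $m>k$.*

*Proof.* Suppose that for all large $m$ there is $g_m\in Y_{m,k}$ with $\|Q_mf-g_m\|<\varepsilon_m$.

Let $k<l<m$. Then $\pi_{m,l}g_m=0$. The maps $\Theta_{m-1,j}$ take values in $F_{m-1}\subset\ker\pi_{m,l}$. So by (c), the vector $\pi_{m,l}Q_mf$ differs by at most $\varepsilon_m$ from
$$\pi_{m,l}f-(1-\kappa)\sigma_{m,l}f=\sigma_{m-1,l}f-\sigma_{m,l}f .$$
Thus $\|\sigma_{m-1,l}f-\sigma_{m,l}f\|\le2\varepsilon_m$ for all large $m$ and all $k<l<m$. Telescoping and (4.8) give
$$\|\sigma_{m,l}f\|\le2\sum_{n>m}\varepsilon_n\qquad(k<l<m).$$
Consequently
$$\|G_mf\|\le\sum_{l\le k}c_l\|\sigma_{m,l}f\|+2\Big(\sum_{l<m}c_l\Big)\sum_{n>m}\varepsilon_n\longrightarrow0,$$
and so $P_mf-g_m\to0$.

Now write
$$g_m=t_m\psi_{m-1}+h_m+\sum_{l\le k}\Xi_{m,l}\,\alpha_{m,l}$$
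with $t_m\in\mathbb C$, $h_m\in\operatorname{ran}\iota_{m,+}+\operatorname{ran}\iota_{m,0}$ and $\alpha_{m,l}\in\mathbb C^{d_l}$. We have $\alpha_{m,l}=-\pi_{m,l}g_m$, and this tends to zero because $\pi_{m,l}P_mf=\pi_{m,l}f\to0$. Since $\|\Xi_{m,l}\|\le c_l+1$, we conclude that
$$P_mf-t_m\psi_{m-1}-h_m\longrightarrow0.\tag{4.9}$$

Applying the contractions $\pi_{m-1,+}$ to (4.9) shows $t_m\pi_{m-1,+}\psi_{m-1}\to0$. By (a) it follows that $t_mP_{m-2}\psi_{m-1}\to0$. Applying a fixed $P_i$ to (4.9) now gives
$$P_if=\lim_mP_i(t_mP_{m-2}\psi_{m-1})=0 .$$
This holds for every $i$, so $f=0$ by Proposition 3.2 (ii), a contradiction. ∎

*Proof (of Theorem 4.1).* Let $T$ be the positive operator of Lemma 4.3. Let $\mathcal M$ be a closed $T$-invariant subspace containing a unit vector $f$, and fix $k\ge1$.

By Lemma 4.4 there is $m>k$ such that $g:=Q_mf$ satisfies the hypotheses of (e). We obtain $p\in\mathcal P_m$ with $\|p(T_m)Q_mf-ky_k\|<6$. Lemma 4.3 then gives $\|p(T)f-ky_k\|<7$. Hence
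$$\operatorname{dist}(y_k,\mathcal M)\le7/k\quad\text{for every }k.$$
Every real vector is the limit of a subsequence of $(y_k)$, so $\mathcal M=X$. ∎

## 5. AM- and AL-spaces

We finally check the hypothesis of Theorem 4.1 for the standard classes of Banach lattices.

**Corollary 5.1.** *A separable Banach lattice $X$ carries a transitive positive operator in each of the following cases.*

(i) *$X$ has a closed sublattice which is lattice isomorphic to $\ell^1$.*

(ii) *$X$ is non-reflexive and has order continuous norm.*

*In particular, this applies to $c_0$ and to every separable infinite-dimensional AL-space, such as $\ell^1$ and $L^1[0,1]$.*

*Proof.* (i) Let $(e_j)$ be the disjoint positive sequence corresponding to the unit vectors of $\ell^1$. By the Hahn–Banach theorem and passage to the modulus, there is $x'\ge0$ with $x'(e_j)\ge1$ for all $j$. In the notation of the proof of Lemma 3.3, put $e_j':=x'_{e_j}/x'(e_j)$. Disjointness gives $e_i'(e_j)=\delta_{ij}$ and $\sum_je_j'(|x|)\le x'(|x|)$. This defines $J$ and $R$.

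(ii) A non-reflexive Banach lattice has a closed sublattice which is lattice isomorphic to $\ell^1$ or to $c_0$ (see Theorem 2.4.15 of [MN91]). By (i) we only need to treat $c_0$. Let $(e_j)$ correspond to its unit vectors, and let $B_j$ be the band projection onto the band generated by $e_j$. Choose positive functionals $x_j'$ of norm one with $x_j'(e_j)=\|e_j\|$, and put $e_j':=x_j'B_j/\|e_j\|$. The sequence $(B_j|x|)$ is disjoint and order bounded, so it tends to zero by order continuity. Thus $Rx:=(e_j'(x))_j$ maps $X$ into $c_0$, as required. ∎

For spaces of continuous functions, Krein's theorem turns out to be the only obstruction.

**Corollary 5.2.** *For a second countable locally compact Hausdorff space $K$ with at least two points, the following are equivalent.*

(a) *Every positive operator on $C_0(K)$ has a non-trivial closed invariant subspace.*

(b) *$K$ is compact.*

*Proof.* If $K$ is compact, the adjoint of a positive operator has an eigenvector by Krein's theorem. The kernel of this eigenvector is a non-trivial closed invariant subspace.

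If $K$ is not compact, choose distinct points $t_j$ leaving every compact set. Choose disjointly supported functions $e_j\in C_0(K)$ with $0\le e_j\le1=e_j(t_j)$. Then Theorem 4.1 applies with $Z=c_0$, $J\alpha:=\sum_j\alpha_je_j$ and $Rf:=(f(t_j))_j$. ∎

**Remark 5.3.** Rescaling the operator on $\ell^1$ gives a substochastic matrix without non-trivial closed invariant subspaces. Likewise, $(e^{tT})_{t\ge0}$ is a uniformly continuous positive semigroup without common non-trivial closed invariant subspaces.

**Remark 5.4.** The proof needs both the maps $\sigma_{m,l}$ and the maps $\Theta_{m,l}$ to be bounded uniformly in $m$. On the $\ell^p$-sections of the bundle, with $1<p<\infty$, the first requirement fails for $\kappa=1$ and the second for $\kappa=0$. We do not know whether an infinite-dimensional reflexive Banach lattice can carry a transitive positive operator.
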